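\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\sig}{\sigma}
\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{The largest fibers of a general projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fibers of a general linear projection to $\pp^{n+c}$ of a smooth complex projective variety of dimension $n$, with no hypothesis on the embedding. Lazarsfeld, and Beheshti and Eisenbud, showed that their degrees can be exponential in $\sqrt n$. We prove that for fixed $c\geq 1$ the largest possible degree has order {\it exactly} $2^{\sqrt n}n^{-c/4}$. Let $\ka$ be the largest integer with $\ka(\ka+c)\leq n$. When $c=1$, we show that the largest degree is asymptotic to $\binom{\ka+1}{\lceil\ka/2\rceil}$, and equal to this number for all large $n$ of the form $\ka(\ka+1)$. Finally, the largest multiplicity of the image (or, when $c=0$, the largest local degree) is asymptotic to $2^{\ka}$.
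\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Projection from a general center is the oldest way of replacing a smooth projective variety by a birational model of small codimension. The model is usually singular, and what can be learned from it depends on how bad its singularities are. Two basic measures of this are the degrees of the scheme-theoretic fibers of the projection and the multiplicities of the points of its image. A general plane projection of a curve has at worst double points, and a general projection of a surface to $\pp^3$ has at worst triple points. Our aim is to determine what replaces these numbers in high dimension.

\medskip
Let $X$ be smooth of dimension $n$, and let $\pi:X\to\pp^{n+c}$ be a general projection with $c\geq1$. When $n$ is small the classical pattern persists. Mather \cite{M} proved that a fiber never has more than $n/c+1$ distinct points, and his normal forms show that when $c=1$ and $n\leq 14$ its degree is at most $n+1$; see \cite[\S2]{BE}. Lazarsfeld \cite[Prop.~7.2.17]{L} discovered that the pattern breaks down. If the embedding is sufficiently positive, then $\pi$ has points of corank
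\[
\ka=\ka(n,c):=\max\{k\geq 0: k(k+c)\leq n\},
\]
and at these the image has multiplicity at least $2^{\ka}$. Beheshti and Eisenbud \cite[\S2]{BE} deduced that for $c=1$ there are fibers of degree at least
\[
\beta(\ka):=\binom{\ka+1}{\lceil \ka/2\rceil},
\]
a number of order $2^{\sqrt n}n^{-1/4}$. They bounded a different, deformation-theoretic invariant of the fibers by $n/c+1$, and they pointed out that for the degree itself they knew of no upper bound in terms of $n$ and $c$ alone. More recently, Ran \cite{R} gave the asymptotic upper bound $2^{\sqrt n+1}$ for nondegenerate varieties of large codimension. For generic families of equidimensional germs, multiplicity bounds in terms of the number of parameters go back to Gabrielov and Khovanskii \cite{GK}.

\medskip
In this paper we determine the growth of the largest fiber. Let $\Lambda(n,c)$ denote the supremum of the degrees of the fibers of a general projection, taken over all $X$ and all embeddings. We show that
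\[
\Lambda(n,1)=\bigl(1+O(\ka^{-1/2}\log\ka)\bigr)\,\beta(\ka),
\]
so that the lower bound of Beheshti and Eisenbud is asymptotically exact. For every fixed $c\geq 1$ we show that
\[
\Lambda(n,c)\asymp 2^{\sqrt n}\,n^{-c/4}.
\]
This improves the upper bound in \cite{R} by a factor of order $n^{c/4}$, and it requires nothing of the embedding. We also prove that the largest multiplicity of the image is $(1+o(1))2^{\ka}$, and that the same estimate holds for the largest local degree of a general projection to $\pp^n$.

\medskip
The proofs count conditions. A point of corank $k$ uses $k(k+c)$ of the $n$ available conditions, and it determines a system of $k+c$ quadrics in $k$ variables. Even when $k=\ka$, about $2\ka$ conditions may be left over with which to make this system special. We must show that they cannot appreciably increase the length of the fiber. Semicontinuity works against us, and the length for a {\it general} system is understood only through Lefschetz properties, which may fail for special ones. We get around this by showing that every invariant family of small codimension contains a direct sum of two systems. One summand involves almost all of the variables and can be chosen freely. The other absorbs all of the conditions, and has as many equations as variables; we control its excess intersection with a vanishing theorem.

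\subsection{Conventions}\label{conventions}
The ground field is $\C$. We fix $c\geq0$ and put $p:=n+c$. Throughout, $X\subset\pp^N$ is a smooth irreducible projective variety of dimension $n\geq1$, with $N\geq p$, and $V$ is the space of linear forms on $\pp^N$. A {\it projection} $\pi:X\to\pp^p$ is the finite morphism given by a tuple $(s_0,\dots,s_p)\in V^{p+1}$ with no common zero on $X$. It is {\it general} if the tuple lies in a suitable dense open set, and {\it very general} if it lies in a suitable countable intersection of such sets. Implied constants may depend on $c$, but never on $n$, $X$ or $N$. The empty set has infinite codimension and dimension $-1$.

\medskip
Given $x\in X$, let $g=(g_1,\dots,g_p)$ be the germ of $\pi$ at $x$, in coordinates centered at $\pi(x)$, and let $I_x\subset\oo_{X,x}$ be the ideal generated by the $g_i$. We write $\ell(x)$ for the colength of $I_x$, and $e(x)$ for its Hilbert--Samuel multiplicity. Thus $e(x)$ is the colength of $n$ general linear combinations of the $g_i$, and $\ell(x)\leq e(x)$. The degree of the fiber over $y$ is $\sum_{\pi(x)=y}\ell(x)$. If $c\geq1$, a general projection is birational onto its image, whose multiplicity at $y$ is $\sum_{\pi(x)=y}e(x)$; see \cite[Ex.~4.3.6]{F}. If $c=0$, then $e(x)=\ell(x)$ is the local degree.

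\medskip
The {\it corank} of $x$ is $k=\dim\ker dg_x$. After an analytic change of coordinates on $X$, and multiplication of $g$ by an invertible matrix of functions, we have
\begin{equation}\label{normal_form}
g=(f_1,\dots,f_{k+c},z_{k+1},\dots,z_n),\qquad f_i\in\mm^2\subset\oo_k:=\C\{z_1,\dots,z_k\}.
\end{equation}
Then $\ell(x)$ and $e(x)$ are the colength and multiplicity of the ideal $(f)\subset\oo_k$. Let $S=\C[z_1,\dots,z_k]$, and let
\[
\QQ_{k,c}:=(S_2)^{k+c}
\]
be the space of $(k+c)$-tuples of quadratic forms. A subset of $\QQ_{k,c}$ is {\it invariant} if it is stable under $\GL_k\times\GL_{k+c}$. The terms of degree two in $f$ form the {\it quadratic part} $q\in\QQ_{k,c}$ of $g$. It represents the intrinsic second derivative of $g$, and so is well defined up to this action.

For an integer $D\geq2$ and a real number $h$, we set
\[
\la_D(q):=\dim S/\bigl((q)+\mm^{D+1}\bigr),\qquad
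\BB_{k,c}(h):=\{q\in\QQ_{k,c}:\la_D(q)>h\}.
\]
The function $\la_D$ is upper semicontinuous. Hence $\BB_{k,c}(h)$ is closed and invariant, as is each of its irreducible components.

\subsection{Roadmap}
Section~\ref{transversality} reduces the problem to one about quadrics. Theorem~\ref{reduction} says that lower bounds on the codimensions of the loci $\BB_{k,c}(h)$ give upper bounds on $\ell(x)$ and $e(x)$, whatever the embedding. In Section~\ref{quadrics} we prove the required codimension estimates, which are collected in Theorem~\ref{codimensions}. The direct sum described above comes from Lemma~\ref{universality}, and the excess intersection is bounded in Lemma~\ref{excess}. Section~\ref{main} contains our main results, Theorem~\ref{degree_theorem} on degrees and Theorem~\ref{multiplicity_theorem} on multiplicities, together with the matching lower bounds.

\section{Counting conditions imposed by a point of a fiber}\label{transversality}

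For an arbitrary embedding, linear forms do not generate jets of high order, so we cannot simply appeal to transversality in jet spaces. In this section we prove the following substitute.

\begin{thm}\label{reduction}
Let $D=n(p+1)$. Fix an integer $k$ with $1\leq k\leq\ka$ and a real number $h$, and let $r=n-k(k+c)$. A general projection has no point of corank greater than $\ka$, and its points $x$ of corank $k$ have the following properties.
\begin{itemize}
\item[(a)] If $\cod\BB_{k,c}(h)>r$, then $\ell(x)\leq h$.
\item[(b)] If $\cod\BB_{k,0}(h)>r$, then $e(x)\leq h$.
\end{itemize}
\end{thm}

\begin{rem}
The precise value of $D$ is unimportant; what matters is that it is polynomial in $n$. The next lemma is the stabilization argument of Beheshti and Eisenbud \cite[\S3]{BE}, in a form suited to our needs. Lemma~\ref{quadratic_parts} is a statement of the kind covered by Mather's transversality theorem \cite{M}. We include its short proof.
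\end{rem}

\begin{lemma}\label{stabilization}
Let $\Sigma$ be a smooth irreducible variety, with morphisms $x:\Sigma\to X$ and $t:\Sigma\to V^p$ such that $t(\sig)$ vanishes at $x(\sig)$. Suppose that
\[
\Psi:\Sigma\times V\times\C^p\longrightarrow V^{p+1},\qquad(\sig,s_0,y)\longmapsto(s_0,\,t(\sig)+ys_0)
\]
is dominant. Then there are $\sig\in\Sigma$ and $s_0\in V$, with $s_0$ nonzero at $x(\sig)$, for which the following holds. If $M$ is a finite length quotient of $\oo_{X,x(\sig)}^p$ in which $\dot t/s_0$ vanishes for every $\dot t$ in the image of $dt_\sig$, then $M$ has length at most $p$.
\end{lemma}

\begin{proof}
Choose a general point $(\sig,s_0,y)$. The differential of $\Psi$ is surjective there. A tangent vector that maps to $(0,v)$ has zero component along $V$, so every $v\in V^p$ has the form $\dot t+\dot ys_0$ with $\dot y\in\C^p$.

Let $M_0\subset M$ be the image of the constant vectors. We have just seen that $v/s_0$ maps into $M_0$ for every $v\in V^p$. Therefore $M_0$ is stable under multiplication by the functions in $V/s_0$. These generate the coordinate ring of $X\setminus\{s_0=0\}$, which surjects onto every Artinian quotient of $\oo_{X,x(\sig)}$. So $M_0$ is a submodule. It contains a set of generators, and hence $M=M_0$.
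\end{proof}

Both of our applications begin in the same way. Suppose that the projections having a point $x$ of some given type are Zariski dense. By symmetry in the $s_i$, those having such a point with $s_0(x)\neq0$ are dense too. Put $y_i=s_i(x)/s_0(x)$ and $t_i=s_i-y_is_0$. Then $t$ vanishes at $x$, and $t/s_0$ is the germ of $\pi$ there. So if a constructible set parameterizes all pairs $(t,x)$ of the given type, possibly with extra data, and we cut it into finitely many smooth irreducible pieces, one piece $\Sigma$ satisfies the hypothesis of Lemma~\ref{stabilization}.

\begin{lemma}\label{quadratic_parts}
Let $k\geq1$, and let $E\subset\QQ_{k,c}$ be closed and invariant, with $\cod E>n-k(k+c)$. A general projection has no point of corank $k$ with quadratic part in $E$.
\end{lemma}

\begin{proof}
Otherwise we obtain a family $\Sigma$ of pairs $(t,x)$ of corank $k$ with quadratic part in $E$, and a pair $(\sig,s_0)$ as in Lemma~\ref{stabilization}. Near $\sig$, write $t/s_0$ as a family of germs $g$, in coordinates $z$ centered at the moving point $x$. Let $R\subset\oo_n^p$ be the submodule generated, at $\sig$, by the vectors
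\[
\partial g/\partial z_i,\qquad \partial g/\partial\sig_l,\qquad g_i\mathbf e_j,
\]
where the $\sig_l$ are coordinates on $\Sigma$ and the $\mathbf e_j$ are the standard basis vectors. By the chain rule $R$ contains every $\dot t/s_0$. So $M=\oo_n^p/(R+\mm^3\oo_n^p)$ has length at most $p$.

The chain rule also shows that this length is unaffected by coordinate changes fixing the origin and by multiplication of $g$ by invertible matrices, even when these depend on the parameters. As the corank is constant, we may put the whole family in the form \eqref{normal_form}. Then $M$ is the quotient of $(\oo_k/\mm^3)^{k+c}$ by the linear span of the $k$ vectors $\partial f/\partial z_i$ and the vectors
\[
z_j\,\partial q/\partial z_i,\qquad q_i\mathbf e_j,\qquad \partial q/\partial\sig_l.
\]
The displayed vectors span the image of the differential of the natural map from a neighborhood of $(1,1,\sig)$ in $\GL_k\times\GL_{k+c}\times\Sigma$ to $\QQ_{k,c}$. That map takes values in $E$, so its rank is at most $\dim E$. Consequently
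\[
p\geq\dim M\geq(k+c)(k+1)-k+\cod E=k(k+c)+c+\cod E>n+c,
\]
which is absurd.
\end{proof}

\begin{lemma}\label{arcs}
For a very general projection, $\mm_x^{p+1}$ lies in the integral closure of $I_x$ for every $x\in X$.
\end{lemma}

\begin{proof}
By the valuative criterion, we must exclude arcs $\gamma(\tau)$ centered at $x$ along which $\mm_x$ has order $b\geq1$ and $I_x$ has order at least $w:=(p+1)b+1$. It suffices to show that for each $b$ the projections admitting such an arc are not dense.

Suppose that they are. We obtain a family $\Sigma$ of pairs $(t,\gamma)$, in which $\gamma$ is an arc modulo $\tau^w$ of order $b$ on which $t$ vanishes. Take $(\sig,s_0)$ as in Lemma~\ref{stabilization}, fix coordinates on $X$ centered at $x(\sig)$, and put $g=t/s_0$. Differentiating the congruence $g(\gamma)\equiv0$, first along $\Sigma$ and then in $\tau$, gives
\begin{equation}\label{two_derivatives}
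\dot g(\gamma)+dg(\gamma)\,\dot\gamma\equiv0\pmod{\tau^w},\qquad dg(\gamma)\,\gamma'\equiv0\pmod{\tau^{w-1}}.
\end{equation}
Let $A=\C[\tau]/(\tau^{w-b})$. The vector $\gamma'/\tau^{b-1}$ is nonzero at $\tau=0$, and by the second congruence it lies in the kernel of $dg(\gamma):A^n\to A^p$. The image of $dg(\gamma)$ is therefore generated by $n-1<p$ elements. By the Smith normal form, it is killed by some $A$-linear surjection $A^p\to A$.

Let $M$ be the image of the composite $\oo_{X,x(\sig)}^p\to A^p\to A$, whose first arrow is pullback along $\gamma$. By the first congruence in \eqref{two_derivatives}, every $\dot t/s_0$ vanishes in $M$. On the other hand, $M$ contains a unit $v$ of $A$. If $z$ is a coordinate of order $b$ along $\gamma$, then $v,zv,\dots,z^pv$ have the distinct orders $0,b,\dots,pb$, all less than $w-b$. So $M$ has length at least $p+1$, contradicting Lemma~\ref{stabilization}.
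\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduction}]
The bound on the corank follows from Lemma~\ref{quadratic_parts}, with $E$ equal to the whole space. The inequalities $\ell(x)\leq h$ and $e(x)\leq h$ are constructible conditions on a jet of bounded order. Thus (a) and (b) are constructible conditions on $\pi$, and it is enough to prove them when $\pi$ is very general.

Write the germ at $x$ as in \eqref{normal_form}, and let $P$ be a general $k\times(k+c)$ matrix. The ideal $J=(Pf)\subset\oo_k$ is a reduction of $(f)$, so by Lemma~\ref{arcs} its integral closure contains $\mm^{p+1}$. The Brian\c{c}on--Skoda theorem \cite{BS} states that $\overline{J^k}\subset J$. Hence $\mm^{D}\subset J\subset(f)$. Passing to ideals of initial forms, we obtain
\begin{equation}\label{truncation}
\ell(x)\leq\la_D(q),\qquad e(x)\leq\la_D(Pq).
\end{equation}
For (a), apply Lemma~\ref{quadratic_parts} to $E=\BB_{k,c}(h)$. For (b), let $E$ be the set of $q$ such that $Pq\in\BB_{k,0}(h)$ for {\it every} $P$. It is closed and invariant. It has codimension greater than $r$, as one sees by letting $P$ select the first $k$ entries. So $q\notin E$ by Lemma~\ref{quadratic_parts}, and then $\la_D(Pq)\leq h$ for general $P$.
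\end{proof}

\section{Counting conditions imposed by degenerate systems of quadrics}\label{quadrics}

We now estimate the codimensions that appear in Theorem~\ref{reduction}. Throughout this section we fix integers $D\geq2$ and $r\geq0$, and we set
\begin{equation}\label{parameters}
a:=\lfloor\sqrt r\rfloor,\qquad u:=\lceil(2r)^{1/3}\rceil,\qquad \varepsilon(k):=(2D+2)^u\,k^{4a+2}.
\end{equation}

\begin{thm}\label{codimensions}
Each of the following loci has codimension greater than $r$:
\begin{itemize}
\item[(i)] $\BB_{k,0}\bigl(2^k(D+1)^u\bigr)$, for every $k\geq1$;
\item[(ii)] $\BB_{k,0}\bigl(2^k+\varepsilon(k)\bigr)$, for every $k\geq a+2$;
\item[(iii)] $\BB_{k,c}\bigl((2^s+\varepsilon(s))\,\beta(k_1)\cdots\beta(k_c)\bigr)$, whenever $c\geq1$ and $k=s+k_1+\dots+k_c$, with $s\geq\max(a+2,u)$ and all $k_i\geq1$.
\end{itemize}
\end{thm}

\begin{ex}
Suppose that $D$ is polynomial in $k$. Then (ii) says that it takes at least a constant multiple of $k^2/\log^2k$ conditions to raise $\la_D$ from $2^k$ to $2^k+2^{k/2}$. This is not far from the truth. Making the $k$ quadrics linearly dependent costs about $k^2/2$ conditions, and for $D\geq k$ it gives $\la_D\geq2^{k-1}(D-k+2)$.

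Base loci of positive dimension, on the other hand, are cheap. It costs only $3(k+c)-2(k-2)=k+3c+4$ conditions for $k+c$ quadrics in $\pp^{k-1}$ to share a line. So we may not assume that the base locus is finite, even when $k=\ka$.
\end{ex}

Our first lemma says that an invariant family of small codimension contains {\it every} system in slightly fewer variables and equations. It is similar in spirit to the universality theorems for tensors of high strength in \cite{KZ,BDDE}, with codimension in place of strength.

\begin{lemma}\label{universality}
Let $E\subset\QQ_{k,c}$ be closed, irreducible and invariant, of codimension at most $r$, and let $u\leq s\leq k$. Let $T\subset\QQ_{k,c}$ be the space of tuples whose first $s$ entries are zero and whose other entries involve only $z_{s+1},\dots,z_k$. Then $T\subset E$.
\end{lemma}

\begin{proof}
Let $\rho:\QQ_{k,c}\to T$ be the map that sets $z_1,\dots,z_s$ and the first $s$ entries equal to zero. It is a limit of diagonal elements of $G=\GL_k\times\GL_{k+c}$, so $\rho(E)\subset E$. It therefore suffices to show that $\rho|_E$ is dominant.

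Let $\xi^l_{ij}$, for $i\leq j$, be the linear form that extracts the coefficient of $z_iz_j$ in the $l$th entry. Via $\rho$, the dual $T^\vee$ is the span of those $\xi^l_{ij}$ with $i,j,l>s$. Let $W\subset\QQ_{k,c}^\vee$ be the conormal space to $E$ at a smooth point $q$, so that $\dim W\leq r$. For $g\in G$, the differential of $\rho|_E$ at $gq$ is surjective if and only if $gW\cap T^\vee=0$.

The closure of the orbit of $W$ in the Grassmannian contains a point $W_0$ fixed by any given Borel subgroup. The $\xi^l_{ij}$ have distinct weights for the diagonal torus. So for the appropriate triangular subgroup, $W_0$ is spanned by a set of forms $\xi^l_{ij}$, and this set is closed under lowering any one index. If it contained a form with $i,j,l>s$, it would contain all those with $i,j,l\leq s+1$. But these number $(s+1)^2(s+2)/2>s^3/2\geq r$. Hence $W_0\cap T^\vee=0$. This is an open condition, so it is satisfied by some $gW$.
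\end{proof}

We turn to square systems. Put $m:=k-1$. A nonzero tuple $q\in\QQ_{k,0}$ generates an ideal sheaf $\fa$ on $\pp^m$, with zero set $Z$. Let $U\subset S_2$ be the space of quadrics that are sections of the integral closure $\overline{\fa}(2)$.

\begin{lemma}\label{good_member}
Let $k\geq a+2$, and let $E\subset\QQ_{k,0}$ be closed, irreducible and invariant, of codimension at most $r$. Then $E$ contains a nonzero tuple $q$ for which
\begin{itemize}
\item[(1)] $\dim Z\leq u-1$;
\item[(2)] at each point of $Z$, the differentials of the $q_i$ have rank at least $m-a$; and
\item[(3)] $U$ has codimension at most $r$ in $S_2$.
\end{itemize}
\end{lemma}

\begin{proof}
As $r<k^2$, we have $E\neq\{0\}$. Conditions (1) and (2) are open. Condition (1) is automatic if $u\geq k$. Otherwise it is satisfied by $(0,\dots,0,z_{u+1}^2,\dots,z_k^2)$, which lies in $E$ by Lemma~\ref{universality}.

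The $1$-jets of $k$ quadrics at a given point of $\pp^m$ are arbitrary. It takes $k$ conditions for the quadrics to vanish there, and $(a+1)(a+2)$ more for their $k\times m$ Jacobian matrix to have rank less than $m-a$. Letting the point vary, we see that (2) fails in codimension at least $(a+1)(a+2)+1>r$.

For (3), let $\Gamma\subset\pp^m\times\pp^m$ be the closure of the graph of the rational map defined by $q$. It is the blowup of $\fa$. Call $q$ {\it well ordered} if the second projection of the exceptional divisor misses the point $o=(0:\dots:0:1)$. This is a constructible condition on $q$. The exceptional divisor has dimension at most $m-1$, so any nonzero tuple becomes well ordered after a general linear change of its entries. Hence there is a dense open set $E^\circ\subset E$ of well ordered tuples satisfying (1) and (2).

Let $q\in E^\circ$, and let $\fa'$ be the ideal sheaf generated by $q_1,\dots,q_m$. The fiber of $\Gamma$ over $o$ is the set $\Pi$ of zeros of $\fa'$ outside $Z$. It is projective, and $q_k$ does not vanish on it, so it is finite. Away from this fiber, $\fa$ and $\fa'$ have the same pullback to $\Gamma$. Therefore $\overline{\fa}$ agrees with $\overline{\fa'}$ outside $\Pi$, and is the unit ideal along $\Pi$. Thus $U$ is determined by $q_1,\dots,q_m$ together with a subset of their isolated common zeros.

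Now fix $q_1,\dots,q_m$, and let $q_k$ vary subject to $q\in E^\circ$. It ranges over a set of codimension at most $r$ in $S_2$. Only finitely many spaces $U$ arise, and they cover this set, because $q_k$ always lies in its own $U$. One of them must have codimension at most $r$.
\end{proof}

The next lemma is where the small codimension of $U$ is used. Applying vanishing theorems on a resolution of the base ideal, in order to control excess intersections, follows Ein and Lazarsfeld \cite{EL}.

\begin{lemma}\label{excess}
Let $k\geq a+2$. If a nonzero tuple $q\in\QQ_{k,0}$ satisfies {\rm(1)}, {\rm(2)} and {\rm(3)}, then $\la_D(q)\leq2^k+\varepsilon(k)$.
\end{lemma}

\begin{proof}
Let $Y\to\pp^m$ be a log resolution of $\fa$ that is an isomorphism outside $Z$. Write $\fa\oo_Y=\oo_Y(-F)$, and let $H$ be the pullback of a hyperplane. The $q_i$ generate the line bundle $L:=2H-F$, and they define a morphism $\varphi:Y\to\pp^m$. We put
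\[
v_l:=F\cdot L^{l-1}\cdot H^{m-l},\qquad1\leq l\leq m.
\]
By (1), we have $v_l=0$ whenever $m-l\geq u$.

\medskip
\noindent{\bf Step 1:} {\it $v_l\leq\dim\bigl(S/(U)^{a+1}\bigr)_l$.}
Cut $Y$ successively by $l-1$ general members of $|L|$ and $m-l$ general members of $|H|$. We obtain smooth subvarieties $Y=Y_0\supset\dots\supset Y_{m-1}=C$, possibly disconnected or empty, with no component contained in $F$. In particular $H$ is nef and big on every component of every $Y_i$. Consider
\[
G:=K_Y+(l-1)L+(m-l+3)H=K_{Y/\pp^m}-(l-1)F+lH.
\]
By adjunction, the kernel of the restriction $\oo_{Y_i}(G)\to\oo_{Y_{i+1}}(G)$ is $K_{Y_i}+3H$ plus a nef divisor. The kernel of $\oo_C(G)\to\oo_{C\cap F}(G)$ is $K_C+H+L$. By the Kawamata--Viehweg theorem, all of these kernels have vanishing $H^1$. So $H^0(Y,G)$ surjects onto $H^0(C\cap F,G)$, which has dimension $v_l$. Hence
\[
v_l\leq\dim H^0(Y,G)/H^0(Y,G-F).
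\]
As $K_{Y/\pp^m}$ is effective and exceptional, $H^0(Y,G)$ is a subspace of $S_l$. It remains to check that $H^0(Y,G-F)$ contains every form of degree $l$ in $(U)^{a+1}$.

Let $\Delta$ be a component of $F$, with coefficient $b\geq1$ in $F$ and coefficient $d$ in $K_{Y/\pp^m}$. By (2), the ideal $\fa$ contains $m-a$ members of a coordinate system near each point of $Z$. Each of them vanishes to order at least $b$ along $\Delta$. A normal crossings divisor is log canonical, so $d+1\geq(m-a)b$. A form in $(U)^{a+1}$ vanishes to order at least $(a+1)b$ along $\Delta$, and
\[
(a+1)b+d-lb\geq(m+1-l)b-1\geq0,
\]
as required.

\medskip
\noindent{\bf Step 2:} {\it $v_l\leq k^{4a+2}$.}
By (3), we have $\dim(S/(U))_2\leq r<(a+1)^2\leq\binom{2a+3}{2}$. Macaulay's theorem on the growth of Hilbert functions gives
\[
\dim(S/(U))_i\leq\binom{2a+1+i}{i}\leq(i+1)^{2a+1}\qquad\text{for }i\geq2.
\]
So $\dim(S/(U))_i\leq k^{2a+1}$ for every $i\leq m$, the cases $i\leq1$ being trivial. The $S/(U)$-module $(U)^j/(U)^{j+1}$ is generated by at most $k^{2j}$ forms of degree $2j$. By Step 1,
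\[
v_l\leq k^{2a+1}\sum_{j=0}^ak^{2j}\leq k^{4a+2}.
\]

\medskip
\noindent{\bf Step 3:} {\it Counting solutions.}
Let $g_1,\dots,g_k$ be general linear combinations of $z_1^{D+1},\dots,z_k^{D+1}$, and let $\psi:Y\to\pp^m$ be the morphism they define. Let $\mu$ be the multiplicity at the origin of the system $q+g=0$ on $\C^k$. Since $q+g\equiv q$ modulo $\mm^{D+1}$, we have $\la_D(q)\leq\mu$. The system has no solutions at infinity, so it has $(D+1)^k$ solutions in all, counted with multiplicity.

By Kleiman's transversality theorem, $\varphi$ and $\psi$ agree at exactly
\[
\sum_{j=0}^m(D+1)^{m-j}\,L^j\cdot H^{m-j}
\]
points, none of which lies on $F$. Each of these gives a line in $\C^k$ containing $D-1$ nonzero solutions. Now $L^j\cdot H^{m-j}=2^j-\delta_j$, where $\delta_j=\sum_{l=1}^j2^{j-l}v_l$. Moreover,
\[
(D-1)\sum_{j=0}^m(D+1)^{m-j}2^j=(D+1)^k-2^k.
\]
Therefore
\[
\mu\leq2^k+(D-1)\sum_{j=0}^m(D+1)^{m-j}\delta_j.
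\]
Only the $v_l$ with $m-l<u$ can be nonzero. Thus $\delta_j=0$ unless $m-j<u$, and in every case $\delta_j\leq2^uk^{4a+2}$ by Step 2. It follows that $\mu\leq2^k+(D+1)^u2^uk^{4a+2}=2^k+\varepsilon(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{codimensions}]
In each case we suppose that the locus has a component $E$ of codimension at most $r$, and we find a member of $E$ that violates the inequality defining the locus.

\medskip
\noindent{\it Case} (i). If $u\geq k$, then $\la_D\leq(D+1)^k\leq(D+1)^u$ everywhere. Otherwise $E$ contains $(0,\dots,0,z_{u+1}^2,\dots,z_k^2)$ by Lemma~\ref{universality}, and this tuple has $\la_D\leq2^{k-u}(D+1)^u$.

\medskip
\noindent{\it Case} (ii). Combine Lemmas~\ref{good_member} and~\ref{excess}.

\medskip
\noindent{\it Case} (iii). We use Stanley's observation \cite{S} that the hard Lefschetz theorem applies to the cohomology ring $\C[z_1,\dots,z_b]/(z_1^2,\dots,z_b^2)$ of $(\pp^1)^b$. It shows that multiplication by $(z_1+\dots+z_b)^2$ has maximal rank in each degree, whence
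\begin{equation}\label{stanley}
\dim\C[z_1,\dots,z_b]\big/\bigl(z_1^2,\dots,z_b^2,(z_1+\dots+z_b)^2\bigr)=\beta(b).
\end{equation}
Divide $z_{s+1},\dots,z_k$ into blocks of sizes $k_1,\dots,k_c$, and take the quadrics in \eqref{stanley} for each block. We obtain a tuple $q''$ of $k-s+c$ quadrics in $k-s$ variables, of colength $\beta(k_1)\cdots\beta(k_c)$.

Consider the affine subspace of $\QQ_{k,c}$ formed by the tuples $(q',q'')$, where $q'\in\QQ_{s,0}$ involves only $z_1,\dots,z_s$. By Lemma~\ref{universality}, it meets $E$ at $q'=0$. So it meets $E$ in codimension at most $r$. By (ii), the intersection contains a point with $\la_D(q')\leq2^s+\varepsilon(s)$. The algebra defined by $(q',q'')$ is the tensor product of those defined by $q'$ and $q''$, and hence
\[
\la_D(q',q'')\leq\bigl(2^s+\varepsilon(s)\bigr)\,\beta(k_1)\cdots\beta(k_c).\qedhere
\]
\end{proof}

\section{Fibers of maximal degree and points of maximal multiplicity}\label{main}

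Recall that for $c\geq1$ the number $\Lambda(n,c)$ is the supremum, over all $X\subset\pp^N$ of dimension $n$, of the largest degree of a fiber of a general projection to $\pp^{n+c}$. Define $\mathrm M(n,c)$ in the same way, using the largest multiplicity of a point of the image if $c\geq1$, and the largest local degree if $c=0$. We continue to write $\ka=\ka(n,c)$, so that $\ka=\sqrt n+O(1)$.

\begin{thm}\label{degree_theorem}
For every fixed $c\geq1$, we have $\Lambda(n,c)\asymp2^{\sqrt n}n^{-c/4}$ as $n\to\infty$. When $c=1$,
\[
\binom{\ka+1}{\lceil\ka/2\rceil}\leq\Lambda(n,1)\leq\left(1+O\Bigl(\frac{\log\ka}{\sqrt\ka}\Bigr)\right)\binom{\ka+1}{\lceil\ka/2\rceil},
\]
and the first inequality is an equality for all large $n$ of the form $\ka(\ka+1)$.
\end{thm}

\begin{thm}\label{multiplicity_theorem}
For every fixed $c\geq0$, we have
\[
2^\ka\leq\mathrm M(n,c)\leq2^\ka+\exp\bigl(O(\ka^{2/3}\log\ka)\bigr)
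\]
as $n\to\infty$. The first inequality is an equality for all large $n$ of the form $\ka(\ka+c)$.
\end{thm}

\begin{rem}
The lower bounds hold for {\it every} $X$, once it is embedded by the cube of a very ample line bundle. They rest on Lazarsfeld's argument \cite[Prop.~7.2.17]{L}, and the lower bound for $\Lambda(n,1)$ is that of \cite[\S2]{BE}. We give the proofs because we need all values of $c$.
\end{rem}

\subsection{Lower bounds}
Suppose that $\oo_X(1)=\mathcal A^3$, with $\mathcal A$ very ample. The bundles $\Omega_X\otimes\mathcal A^2$ and $\pi^*(T_{\pp^p}(-1))$ are globally generated, so $\Omega_X\otimes\pi^*T_{\pp^p}$ is ample. The theorem of Fulton and Lazarsfeld \cite[Thm.~7.2.1]{L} states that, under this ampleness hypothesis, every degeneracy locus of $d\pi$ of nonnegative expected dimension is nonempty. As $\ka(\ka+c)\leq n$, a general $\pi$ has a point of corank $\ka$. The lower bounds in both theorems now follow from the next lemma.

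\begin{lemma}\label{lower}
At a point $x$ of corank $k\geq1$ we have $e(x)\geq2^k$. If $c\geq1$, then $\ell(x)\geq2^{k-2}\lceil\sqrt{ck}\,\rceil^{-c}$. If $c=1$, then $\ell(x)\geq\beta(k)$.
\end{lemma}

\begin{proof}
The first assertion holds because $(f)\subset\mm^2$. For the others, semicontinuity allows us to perturb $f$ so that $q_1,\dots,q_k$ form a regular sequence. Then $A=\oo_k/(f_1,\dots,f_k)$ has Hilbert function $\binom kj$.

Let $b\geq1$, and let $A_b=A/(f_{k+1}^b,\dots,f_{k+c}^b)$. Filtering by monomials in $f_{k+1},\dots,f_{k+c}$ shows that $\dim A_b\leq b^c\dim A_1$. The ideal generated by any one $f_{k+l}^b$ in $A/\mm^{i+1}$ is spanned by its multiples by monomials of degree at most $i-2b$. Therefore, for every $i$,
\[
b^c\,\ell(x)\geq\sum_{j\leq i}\binom kj-c\sum_{j\leq i-2b}\binom kj.
\]
If $c=1$, take $b=1$ and $i=\lceil k/2\rceil$; the right-hand side is $\beta(k)$. In general, take $b=\lceil\sqrt{ck}\,\rceil$ and $i=\lfloor k/2\rfloor$. The first sum is at least $2^{k-1}$, and by Chebyshev's inequality the second is at most $2^kk/(16b^2)\leq2^k/(16c)$.
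\end{proof}

\subsection{Upper bounds}
To add up the contributions of the points of a fiber, we use Mather's inequality \cite{M}, as stated in \cite[Thm.~2.1]{BE}. If $c\geq1$ and the points of a fiber of a general projection have coranks $d_1,d_2,\dots$, then
\begin{equation}\label{mather}
\sum_i\bigl(d_i(d_i+c)+c\bigr)\leq n+c.
\end{equation}

\begin{proof}[Proof of Theorems~\ref{degree_theorem} and~\ref{multiplicity_theorem}]
Only the upper bounds remain. Let $n$ be large, let $\pi$ be general, and put $D=n(p+1)$, so that $\log D=O(\log\ka)$. A point of corank zero has $\ell(x)=e(x)=1$. For a point $x$ of corank $k=\ka-j\geq1$, we apply Theorems~\ref{reduction} and~\ref{codimensions} with $r=n-k(k+c)$. Since $r\leq n$, part (i) of Theorem~\ref{codimensions} yields
\begin{equation}\label{crude}
\ell(x)\leq e(x)\leq2^k\exp\bigl(O(\ka^{2/3}\log\ka)\bigr).
\end{equation}

\medskip
\noindent{\it Case: $j>\ka^{3/4}$.} Here \eqref{crude} gives
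\begin{equation}\label{small_corank}
\ell(x)\leq e(x)\leq2^{\ka-\ka^{3/4}/2}.
\end{equation}

\medskip
\noindent{\it Case: $j\leq\ka^{3/4}$.} As $n<(\ka+1)(\ka+1+c)$, we have $r\leq3\ka(j+1)$. By \eqref{parameters}, both $\log\varepsilon(\ka)$ and $\max(a+2,u)$ are $O(\sqrt{\ka(j+1)}\log\ka)$. So we may choose a constant $C$, depending only on $c$, for which
\[
s:=\bigl\lceil C\sqrt{\ka(j+1)}\,\log\ka\bigr\rceil
\]
satisfies $s\geq\max(a+2,u)$ and $\varepsilon(\ka)\leq2^{s/2}$. Note that $s=O(\ka^{7/8}\log\ka)=o(k)$. Part (ii) of Theorem~\ref{codimensions} gives
\begin{equation}\label{sharp_multiplicity}
e(x)\leq2^k+2^{s/2}.
\end{equation}
If $c\geq1$, write $k-s=k_1+\dots+k_c$ with the $k_i$ as nearly equal as possible. Part (iii) gives
\[
\ell(x)\leq(1+2^{-s/2})\,2^s\,\beta(k_1)\cdots\beta(k_c).
\]
By Stirling's formula, $\beta(b)$ is a constant multiple of $2^bb^{-1/2}(1+O(1/b))$. Therefore
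\begin{equation}\label{order_length}
\ell(x)=O\bigl(2^{\ka}\ka^{-c/2}\bigr),
\end{equation}
and when $c=1$ we have more precisely
\begin{equation}\label{sharp_length}
\ell(x)\leq2^{-j}\Bigl(1+O\Bigl(\frac{s+j}{\ka}\Bigr)\Bigr)\beta(\ka).
\end{equation}
For $j=0$ the relative error in \eqref{sharp_length} is $O(\ka^{-1/2}\log\ka)$. For $j\geq1$, the right-hand sides of \eqref{sharp_multiplicity} and \eqref{sharp_length} are at most $(\frac12+o(1))2^\ka$ and $(\frac12+o(1))\beta(\ka)$, respectively.

\medskip
\noindent{\it Summing over a fiber.} If $c=0$ there is nothing to sum, and \eqref{small_corank} and \eqref{sharp_multiplicity} prove the upper bound for $\mathrm M(n,0)$. Suppose that $c\geq1$, and let $x$ be a point of largest corank in its fiber. By \eqref{mather}, there are at most $n$ other points, each of corank at most $\sqrt{n/2}$. By \eqref{crude}, they contribute at most $2^{3\ka/4}$ in total to the degree and to the multiplicity. Together with \eqref{small_corank}, \eqref{order_length} and \eqref{sharp_length}, this proves the upper bounds in Theorem~\ref{degree_theorem}.

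It also shows that if $x$ has corank less than $\ka$, then the multiplicity is less than $2^\ka$, and for $c=1$ the degree is less than $\beta(\ka)$. If $x$ has corank $\ka$, then by \eqref{mather} the other points have corank at most $\sqrt{3\ka}$. Their total contribution is then $\exp(O(\ka^{2/3}\log\ka))$ by \eqref{crude}. With \eqref{sharp_multiplicity}, this proves the upper bound in Theorem~\ref{multiplicity_theorem}.

\medskip
\noindent{\it The exact values.} Let $n=\ka(\ka+c)$ be large. By what we have just shown, it suffices to consider a point $x$ of corank $\ka$. If $c\geq1$, it is the only point of its fiber, by \eqref{mather}. Now $r=u=0$, so part (i) of Theorem~\ref{codimensions} gives $e(x)\leq2^\ka$. If $c=1$, then $\BB_{\ka,1}(\beta(\ka))$ is a proper closed subset by \eqref{stanley}, and Theorem~\ref{reduction} gives $\ell(x)\leq\beta(\ka)$.
\end{proof}

\begin{rem}
For $c\geq2$ we have determined the order of $\Lambda(n,c)$, but not its leading constant. The tuple $q''$ in the proof of Theorem~\ref{codimensions}(iii) may be replaced by a general one. So the missing ingredient in the upper bound is the asymptotic colength of $k+c$ {\it general} quadrics in $k$ variables, for which Fr\"oberg's conjecture predicts a value. We expect $\Lambda(n,c)$ to be asymptotic to that colength at $k=\ka$.
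\end{rem}

\end{document}
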